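# A universal Steklov spectrum via boundary homogenisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-congruent planar domains with the same Steklov spectrum were recently found by T. Hu, J. Shi and Q. Tang, using conformal maps. We construct Steklov isospectral Euclidean domains in every dimension $d\ge 3$, including continuous families. In fact, there is a single sequence which, up to scale, is the entire Steklov spectrum of an arbitrarily small perturbation of *every* smooth bounded domain. The perturbed boundary is smooth except at one point. There it need not be Lipschitz, but it has any prescribed weaker modulus of continuity, and for this statement that regularity is optimal. The proof adjusts eigenvalues with boundary densities, and then converts the densities into geometry by boundary homogenisation.

## 1. Introduction, main results and setting

### 1.1. Steklov isospectral domains

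Let $\Omega\subset\mathbb R^d$ be a bounded domain, that is, a bounded connected open set. The Steklov problem is
$$
\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega .
$$
If the boundary is continuous and the trace $H^1(\Omega)\to L^2(\partial\Omega)$ is compact, the spectrum is a sequence
$$
0=\sigma_0(\Omega)<\sigma_1(\Omega)\le\sigma_2(\Omega)\le\dots\nearrow\infty .
$$
Girouard and Polterovich [GP, §1.2] raised the question of whether two non-congruent Euclidean domains can have the same Steklov spectrum. Gordon, Herbrich and Webb [GHW] constructed isospectral Riemannian manifolds, but for Euclidean domains their methods only reach mixed Steklov–Neumann problems. The planar case [GP, Open Problem 6] was settled by Hu, Shi and Tang [HST], who found pairs with analytic convex boundary. Their argument depends on conformal invariance, and to our knowledge no example was known in any dimension $d\ge3$.

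The available results in those dimensions point towards rigidity. Balls are determined by their spectrum among smooth domains [Spe]. Rozenblum [Roz] proved that Lipschitz domains with connected boundary satisfy Weyl's law
$$
\#\{k:\sigma_k(\Omega)<\sigma\}\sim \frac{|\mathbb B^{d-1}|}{(2\pi)^{d-1}}\,|\partial\Omega|\,\sigma^{d-1},\tag{1.1}
$$
so their dimension and boundary area are spectral invariants. We show that this rigidity disappears immediately below the Lipschitz class.

Throughout, fix a continuous increasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(s)/s\to\infty$ as $s\to0$. An example is $s\log(1/s)$ for small $s$.

**Definition 1.1.** A bounded domain is *almost Lipschitz* if:

- its boundary is $C^\infty$ away from one point;
- near that point it is the subgraph of an everywhere differentiable function with modulus of continuity $\omega$;
- its boundary has finite area, and the trace $H^1(\Omega)\to L^2(\partial\Omega)$ is compact.

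**Theorem 1.2.** *There is a sequence $0=\ell_0<\ell_1<\ell_2<\dots\nearrow\infty$ with the following property. For every $d\ge3$, every smooth bounded domain $\Omega\subset\mathbb R^d$, every $p\in\partial\Omega$ and every $\varepsilon>0$, there are an almost Lipschitz domain $\Omega'$ and $c>0$ such that*

1. *$\Omega'$ is homeomorphic to $\Omega$ and coincides with it outside $B_\varepsilon(p)$;*
2. *$\big||\partial\Omega'|-|\partial\Omega|\big|<\varepsilon$;*
3. *$\sigma_k(c\,\Omega')=\ell_k$ for every $k\ge0$.*

Thus one isospectral class contains, up to scale, domains of every dimension $d\geq 3$ and of nearly every shape. The proof also gives the following.

**Theorem 1.3.** *Let $d\ge3$.*

(a) *Any finitely many smooth bounded domains in $\mathbb R^d$ have almost Lipschitz perturbations satisfying 1 and 2 above which are isospectral, without any rescaling.*

(b) *There is a continuous one-parameter family of pairwise non-congruent, isospectral, almost Lipschitz domains in $\mathbb R^d$, each homeomorphic to a ball.*

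**Remark 1.4.** By (1.1), Theorems 1.2 and 1.3(a) are false with "Lipschitz" in place of "almost Lipschitz". Conversely, Theorem 1.3(a), applied to two balls of different radii, shows that (1.1) does not extend to any weaker modulus of continuity, even assuming finite area and discrete spectrum. We do not decide whether non-congruent isospectral domains with Lipschitz or smooth boundary exist when $d\ge 3$.

### 1.2. Flexibility of the whole spectrum

Our starting point is an observation made by Bucur and Nahon [BN] in the plane, and by Karpukhin and Lagacé [KL] in all dimensions: a rapidly oscillating boundary imitates any boundary density $\beta\ge1$. In those papers the imitation is approximate, one eigenvalue at a time. We iterate it infinitely often in order to obtain exact equality of all eigenvalues.

Write $x=(x',x_d)$, let $D_r\subset\mathbb R^{d-1}$ be the open disc of radius $r$ about $0$, and put $Q_r=D_r\times(-r,r)$. A domain is *flat* in an open set if it coincides there with $\{x_d<0\}$.

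A *flat family* is a family $\Omega_t=\Phi_t(\Omega_*)$, $t\in[0,1]$, where $\Omega_*$ is a smooth bounded domain, flat in some $Q_{R_0}$, and the $\Phi_t$ are $C^1$ diffeomorphisms of $\mathbb R^d$, equal to the identity on $Q_{R_0}$ and depending continuously on $t$ in the $C^1$ topology. Set
$$
\|f\|_\omega=\sup_{x'\neq 0}\frac{|f(x')|}{|x'|}+\sup_{x'\ne y'}\frac{|f(x')-f(y')|}{\omega(|x'-y'|)} .
$$
If $f$ is supported in $D_{R_0}$ and $\|f\|_\omega<1$, let $\Omega_t(f)$ be the domain equal to $\{x_d<f(x')\}$ in $Q_{R_0}$ and to $\Omega_t$ elsewhere. It is homeomorphic to $\Omega_t$.

**Theorem 1.5.** *Let $(\Omega^i_t)$, $i=1,2,\dots$, be countably many flat families in dimensions $d_i\ge3$, and let $\varepsilon_i\in(0,1)$. There are a sequence $0=\ell_0<\ell_1<\dots\nearrow\infty$, constants $c_i>0$ and functions $f^i_t$ supported in $D_{\varepsilon_i}$ such that, for all $i$ and $t$:*

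1. *$f^i_t$ is smooth away from $0$ and differentiable at $0$, $\|f_t^i\|_\omega<\varepsilon_i$, and $t\mapsto f^i_t$ is continuous for $\|\cdot\|_\omega$;*
2. *$0\le|\partial\Omega^i_t(f^i_t)|-|\partial\Omega_t^i|<\varepsilon_i$;*
3. *the trace operator of $\Omega^i_t(f^i_t)$ is compact, and $\sigma_k(\Omega^i_t(f^i_t))=c_i\ell_k$ for all $k$.*

*If there are finitely many families, one can take every $c_i=1$.*

Besides homogenisation, the proof has three ingredients.

- Small resonators insert eigenvalues at chosen places. This device is familiar from the Neumann problem; see Hempel, Seco and Simon [HSS].
- A transversality property turns approximate equalities into exact ones, in the manner of Colin de Verdière [CdV]. It amounts to linear independence of squares of eigenfunctions, which Privat and Sigalotti [PS] proved to be generic for the Dirichlet Laplacian. We show that it *always* holds for suitable discontinuous densities.
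- An eigenvalue that moves with $t$ is made to trade places with resonators, without any change in the low spectrum.

### 1.3. Plan of the paper

Section 2 introduces the weighted problem and deduces Theorems 1.2 and 1.3 from Theorem 1.5. Section 3 treats resonators, homogenisation and exact corrections. Section 4 combines them to prove Theorem 1.5.

### 1.4. Notation

From now on $d\ge3$. We identify $\mathbb R^{d-1}$ with $\{x_d=0\}$ and write $D_r(z)=z+D_r$. A density on a graph is regarded as a function of $x'$. We fix $\chi\in C_c^\infty(D_1)$ with $0\le\chi\le1$ and $\chi=1$ on $D_{1/2}$. We also fix a Borel set $S\subset\mathbb R^{d-1}$ such that $S$ and its complement both have positive measure in every disc.

## 2. Densities and isospectrality

### 2.1. Variational eigenvalues

A *pair* $(\Omega,\beta)$ consists of a bounded Lipschitz domain and a measurable density on $\partial\Omega$, bounded above and below by positive constants. Its *total mass* is $\int_{\partial\Omega}\beta$. Its eigenvalues are those of the problem with boundary condition $\partial_\nu u=\sigma\beta u$:
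$$
\sigma_k(\Omega,\beta)=\inf_{F}\ \sup_{u\in F\setminus\{0\}}\frac{\int_\Omega|\nabla u|^2}{\int_{\partial\Omega}\beta u^2},\tag{2.1}
$$
where $F$ runs over the $(k+1)$-dimensional subspaces of $H^1(\Omega)$, or of any dense subspace of it; see [GKL]. We call the numerator the *energy* of $u$ and the denominator its *mass*. Eigenfunctions are normalised to have mass one.

We use two standard facts.

**(F1)** On any bounded domain, the functions vanishing near finitely many given points are dense in $H^1$. Indeed, bounded functions are dense, and a cutoff at scale $r$ has energy $O(r^{d-2})$. On a Lipschitz domain these functions can be taken in $C^\infty(\mathbb R^d)$.

**(F2)** An eigenfunction cannot vanish on an open flat piece of the boundary. Otherwise its extension by zero across that piece would be harmonic.

We write $(\Omega_n,\beta_n)\to(\Omega,\beta)$ if there are uniformly bi-Lipschitz maps $\Psi_n:\overline\Omega\to\overline{\Omega_n}$ such that:

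- $\Psi_n\to\mathrm{id}$ uniformly and $D\Psi_n\to I$ in measure;
- the pullbacks of the measures $\beta_n\,dA$ have densities bounded above and below uniformly in $n$, which converge weak-$*$ to $\beta$.

### 2.2. The universal spectrum

Suppose that a smooth domain is $\{x_d<h(x')\}$ near $0$, with $h(0)=0$ and $\nabla h(0)=0$. Replacing $h$ by $(1-\chi(x'/r))h$ makes it flat near $0$. For small $r$ this *flattening* takes place in a small ball, preserves the topology, and changes the area as little as we wish.

*Proof of Theorem 1.2, assuming Theorem 1.5.* For $d\ge3$ and rational $R>0$, let $\mathcal F_{d,R}$ be the space of smooth bounded domains flat in $Q_{2R}$, with the $C^\infty$ topology. Every element close to a given $\Omega_*\in\mathcal F_{d,R}$ is bounded by a normal graph over $\partial\Omega_*$. Hence it has the form $(\mathrm{id}+X)(\Omega_*)$ with $X$ in one of the sets
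$$
\mathcal X_m=\{X\in C^1(\mathbb R^d;\mathbb R^d):\ X=0\text{ on }Q_R\text{ and outside }B_m,\ \|X\|_{C^1}\le\tfrac12,\ \operatorname{Lip}(DX)\le m\}.
$$
Since $\mathcal F_{d,R}$ is second countable, countably many $\Omega_*$ suffice to represent all its elements in this way.

Each $\mathcal X_m$ is convex and compact in $C^1$. It is therefore a continuous image of the Cantor set and, by affine interpolation across the gaps, of $[0,1]$. Consequently there are countably many flat families such that every smooth bounded domain which is flat near $0$, in every dimension $d\ge3$, belongs to one of them. List each family infinitely often, with values of $\varepsilon_i$ tending to zero, and apply Theorem 1.5. This defines $(\ell_k)$.

Given $\Omega$, $p$ and $\varepsilon$, move $p$ to the origin with outward normal $e_d$, and flatten. The result equals $\Omega^i_t$ for some $i$ and $t$, with $\varepsilon_i$ as small as we like. Take $\Omega'=\Omega^i_t(f^i_t)$ and $c=c_i$, and recall that $\sigma_k(c\Omega')=c^{-1}\sigma_k(\Omega')$. ∎

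*Proof of Theorem 1.3, assuming Theorem 1.5.* For (a), flatten each domain and regard it as a constant family.

For (b), consider the ellipsoids with semi-axes $2+t,1,\dots,1$, centred at $-e_d$. Flattening them simultaneously gives a smooth isotopy which is stationary near $0$, hence a flat family. Apply Theorem 1.5. If all modifications are close enough to $0$, the resulting domains still have diameter $2(2+t)$, so no two are congruent. ∎

## 3. Perturbations of the weighted problem

### 3.1. Resonators

For $L\ge1$ let
$$
G=\{x_d<L\chi(x')\},\qquad \Gamma=D_{1/2}\times\{L\}\subset\partial G.
$$
Let $\dot H^1(G)$ be the space of $U\in L^{2d/(d-2)}(G)$ with $\nabla U\in L^2(G)$. Functions with bounded support are dense in it, and its trace on $\Gamma$ is compact. Let $0<\mu_1\le\mu_2\le\dots$ be the eigenvalues of the quotient $\int_G|\nabla U|^2/\int_\Gamma U^2$.

The test function $\max(x_d,0)$ gives $\mu_1\le 2^{d-1}/L$. The Poincaré and trace inequalities on $D_{1/2}\times(L-1,L)$, for functions with mean zero on $\Gamma$, bound $\mu_2$ below independently of $L$. Thus
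$$
\mu_2/\mu_1\to\infty\quad\text{as }L\to\infty. \tag{3.1}
$$
We always take $L$ so large that $\mu_2>\mu_1$. The first eigenfunction then has constant sign, so its integral over $\Gamma$ is nonzero.

Suppose that a pair is flat with density $1$ near $\overline{D_r(z)}$, and let $b>0$. To attach a *resonator* $(z,r,b)$ of small size $r>0$, replace the boundary over $D_r(z)$ by the graph of $rL\chi((x'-z)/r)$, and give this graph the density
$$
1+\frac{\mu_1}{br}\,\mathbf 1_{z+r\Gamma}.
$$
We also allow size zero. Attaching $(z,0,b)$ means taking the direct sum with $\dot H^1(G)$, equipped with energy $\int_G|\nabla U|^2$ and mass $\frac{\mu_1}{b}\int_\Gamma U^2$. This adds to the spectrum the *frequency* $b$ and the *overtones* $b\mu_k/\mu_1$, $k\ge2$. By convention it leaves the domain and the total mass unchanged.

**Lemma 3.1.** *Let $(\Omega_n,\beta_n)\to(\Omega,\beta)$. Let $z_1,\dots,z_q$, $q\ge0$, be distinct points with fixed neighbourhoods in which the domains are flat, $\beta_n=1$ and $\Psi_n=\mathrm{id}$. Attach to the $n$-th pair resonators*
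$$
(z_{i,n},r_{i,n},b_{i,n})\to(z_i,0,b_i),\qquad r_{i,n}>0,\quad b_i>0 .
$$
*Then each eigenvalue converges to the corresponding eigenvalue of $(\Omega,\beta)$ with the resonators $(z_i,0,b_i)$ attached.*

*If $u_n$ are normalised eigenfunctions with bounded eigenvalues, then along a subsequence the functions*
$$
u_n\circ\Psi_n\qquad\text{and}\qquad U_{i,n}=r_{i,n}^{(d-2)/2}\,u_n(z_{i,n}+r_{i,n}\,\cdot\,)
$$
*converge weakly in $H^1$ on bounded sets to the components of a normalised eigenfunction $(u,U_1,\dots,U_q)$ of the limit problem.*

*Proof.* Let $v\in H^1(\Omega)$ vanish near the $z_i$, and let $V_i\in\dot H^1(G)$ have bounded support. By (F1) such tuples are dense. For large $n$, the terms of
$$
v_n=v\circ\Psi_n^{-1}+\sum_i r_{i,n}^{-(d-2)/2}\,V_i\big((\cdot-z_{i,n})/r_{i,n}\big)
$$
have disjoint supports. The energy and mass of $v_n$ converge to those of $(v,V_1,\dots,V_q)$. This gives the upper bound for the limit of each eigenvalue.

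Now let $u_n$ have bounded energy and mass. Then $u_n\circ\Psi_n$ is bounded in $H^1(\Omega)$. The rescaling preserves the energy and the $L^{2d/(d-2)}$ norm. By the Sobolev and Poincaré inequalities, $U_{i,n}$ is therefore bounded in $H^1$ on bounded subsets of $G$, and its weak limits lie in $\dot H^1(G)$. The mass of $u_n$ equals
$$
\int_{\partial\Omega_n}\beta_nu_n^2+\sum_i\Big(\frac{\mu_1}{b_{i,n}}\int_\Gamma U_{i,n}^2+O(r_{i,n})\Big).
$$
By compactness of traces, this converges to the mass of the weak limit.

The energy is lower semicontinuous. To see this, restrict it to the complement of the balls $B_\eta(z_i)$ and to the balls $B_{r_{i,n}/\eta}(z_{i,n})$, which are disjoint for large $n$, and then let $\eta\to0$.

Apply these two facts to linear combinations of the first $k+1$ eigenfunctions. This gives the lower bound for the limit of $\sigma_k$. Finally, testing the equation for $u_n$ against $v_n$ shows that the weak limit is an eigenfunction. ∎

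The next lemma says that a resonator of positive size repels an eigenvalue of the pair.

**Lemma 3.2.** *In Lemma 3.1, let $q=1$. Suppose that $b_1=\sigma_j(\Omega,\beta)$ is a simple eigenvalue of $(\Omega,\beta)$ whose eigenfunction satisfies $\varphi(z_1)\ne0$. Then, for large $n$, the $n$-th pair with its resonator attached has $\sigma_j<\sigma_{j+1}$.*

*Proof.* Write $(z,r,b)$ for the $n$-th resonator, and let $\varphi_n$ be the $j$-th eigenfunction of $(\Omega_n,\beta_n)$. By Lemma 3.1 and elliptic regularity we may assume that $\varphi_n\to\varphi$, in $C^1$ near $z_1$. Extend $\varphi_n$ to the added region $W$ by $\varphi_n(x',0)$.

Suppose that $\sigma_j=\sigma_{j+1}=\lambda_n$ along a subsequence. Choose a normalised eigenfunction $u_n$ for $\lambda_n$ with $\int_{\partial\Omega_n}\beta_nu_n\varphi_n=0$. Its limit $(u,U)$ has eigenvalue $b_1$, and $u$ is orthogonal to $\varphi$. Hence $u=0$ and $U$ is a first eigenfunction on $G$. In particular $\int_\Gamma U\ne0$.

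The equation for $\varphi_n$ gives $\int_{\Omega_n}\nabla u_n\cdot\nabla\varphi_n=0$. Let $\Sigma$ be the new boundary over $D_r(z)$. Testing the equation for $u_n$ against $\varphi_n$ gives
$$
\frac1{\lambda_n}\int_W\nabla u_n\cdot\nabla\varphi_n-\int_\Sigma u_n\varphi_n+\int_{D_r(z)}u_n\varphi_n=\frac{\mu_1}{br}\int_{z+r\Gamma}u_n\varphi_n .
$$
Each term on the left is $O(r^{d/2})$. The right side is
$$
r^{d/2-1}\Big(\frac{\mu_1}{b_1}\varphi(z_1)\int_\Gamma U+o(1)\Big),
$$
a contradiction. ∎

### 3.2. Boundary homogenisation

We need a version of the construction in [BN, KL] that depends continuously on a parameter and leaves the density in place on a small disc.

**Proposition 3.3.** *Let $\Omega_t$ be a flat family and $0<\rho<R\le R_0$. Let $f_t\in C_c^\infty(D_{R_0})$ be continuous in $t$, with $\|f_t\|_\omega<1$. Let $\beta_t\ge1$ be uniformly bounded densities on $\partial\Omega_t(f_t)$, equal to $1$ except on the graph over $D_R$, and continuous in $t$ in $L^1$. Put $\beta_t^\circ=\beta_t$ over $D_\rho$ and $\beta_t^\circ=1$ elsewhere.*

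*There are continuous families $f^n_t\in C_c^\infty(D_{R_0})$, with $f_t^n-f_t$ supported in a compact subset of $D_R\setminus\overline{D_\rho}$ depending only on $n$, such that uniformly in $t$:*

1. *$\|f^n_t-f_t\|_\omega\to0$;*
2. *$\int_{\partial\Omega_t(f^n_t)}v\beta_t^\circ\to\int_{\partial\Omega_t(f_t)}v\beta_t$ for each $v\in C(\mathbb R^d)$;*
3. *$\sigma_k(\Omega_t(f_t^n),\beta_t^\circ+h)\to\sigma_k(\Omega_t(f_t),\beta_t+h)$ for each $k$, uniformly in $h\in L^\infty(D_\rho)$ with $|h|\le\frac12$.*

We will use the following observation. If $f_n\to0$ uniformly, and the $f_n$ are equi-Lipschitz and vanish on a fixed neighbourhood of $0$, then
$$
\|f_n\|_\omega\to0. \tag{3.2}
$$
Indeed, use the Lipschitz bound and $s/\omega(s)\to0$ for nearby points, and the uniform bound for the others.

*Proof.* The function
$$
\Theta(p,a)=\frac1{2\pi}\int_0^{2\pi}\sqrt{1+|p+a\cos\theta\,e_1|^2}\;d\theta
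$$
is even and strictly convex in $a$. For $a\ge0$ it increases from $\sqrt{1+|p|^2}$ to $\infty$. Define $a_t\ge0$ on $D_R\setminus\overline{D_\rho}$ by
$$
\Theta(\nabla f_t,a_t)=\beta_t\sqrt{1+|\nabla f_t|^2}.\tag{3.3}
$$
It is bounded and continuous in $t$ in $L^1$. Cutting off and mollifying gives uniformly bounded $a_t^m\in C^\infty_c(D_R\setminus\overline{D_\rho})$, continuous in $t$, which converge to $a_t$ in $L^1$ uniformly in $t$. Define $\beta^m_t$ from $a^m_t$ by (3.3) on the annulus, and let it equal $\beta_t$ elsewhere. Then $\beta^m_t\to\beta_t$ in the same sense.

Fix $m$ and set
$$
f^{m,n}_t=f_t+\tfrac1n\,a^m_t\sin(nx_1).
$$
By (3.2), $\|f_t^{m,n}-f_t\|_\omega\to0$. Stretching vertically a layer of depth $C/n$ below the graph of $f_t$, with $C>2\sup a_t^m$, maps $\Omega_t(f_t)$ onto $\Omega_t(f^{m,n}_t)$. These maps are uniformly bi-Lipschitz, and equal the identity outside a set of volume $O(1/n)$. The new area element is
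$$
\sqrt{1+|\nabla f_t+a^m_t\cos(nx_1)e_1|^2}+O(1/n),
$$
which converges weak-$*$ to $\Theta(\nabla f_t,a_t^m)$. Hence, whenever $t_n\to t$ and $h_n\to h$ weak-$*$,
$$
\big(\Omega_{t_n}(f^{m,n}_{t_n}),\beta^\circ_{t_n}+h_n\big)\to\big(\Omega_t(f_t),\beta^m_t+h\big).
$$
The set of parameters $(t,h)$ is sequentially compact. Lemma 3.1 with $q=0$ therefore gives 2 and 3, uniformly, with $\beta^m_t$ in place of $\beta_t$. The same argument applies to the limit $m\to\infty$, and a diagonal sequence finishes the proof. ∎

### 3.3. Exact corrections

For $\gamma\in C(\overline{D_\rho})$ with $\gamma>1$, let $\beta[\gamma]$ be the density equal to $\mathbf 1_S+\gamma$ on $D_\rho$ and to $1$ elsewhere. The discontinuous term is there for the following reason.

**Lemma 3.4.** *Let a pair be flat near $D_\rho$, with density $\mathbf 1_S+\gamma$ on $D_\rho$. Suppose that $\sigma_1,\dots,\sigma_N$ are simple, with eigenfunctions $\varphi_1,\dots,\varphi_N$. Then $\varphi_1^2,\dots,\varphi_N^2$ are linearly independent on every disc $D\subset D_\rho$.*

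*They remain independent after adding $\varphi^2-\psi^2$ and $\varphi\psi$, where $\varphi,\psi$ are orthonormal eigenfunctions for one eigenvalue larger than $\sigma_N$.*

*Proof.* Near $D$, the even reflection of an eigenfunction $\varphi$ with eigenvalue $\lambda$ satisfies
$$
-\Delta\varphi=\partial_d\big(\lambda\operatorname{sgn}(x_d)\,(\beta\varphi)(x',0)\big).
$$
If its trace is in $L^p_{\rm loc}$, then $\varphi\in W^{1,p}_{\rm loc}$, and the trace theorem improves $p$. Iterating, we get $\varphi\in W^{1,p}_{\rm loc}$ for all $p<\infty$. In particular $\varphi$ is continuous.

Let $\lambda_1,\dots,\lambda_s$ be distinct eigenvalues, and let $q_i$ be a quadratic form in eigenfunctions for $\lambda_i$. Suppose that $F=\sum q_i$ vanishes on $D$. Since $\Delta F$ is quadratic in gradients of eigenfunctions, it lies locally in every $L^p$ up to $D$. By odd reflection $F\in W^{2,p}_{\rm loc}$, so $\partial_\nu F$ is continuous on $D$. On the other hand, the weak form of the boundary condition gives
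$$
\partial_\nu F=2(\mathbf 1_S+\gamma)\sum\lambda_iq_i\quad\text{a.e. on }D.
$$
Thus $\mathbf 1_S\sum\lambda_iq_i$ agrees almost everywhere with a continuous function. By the choice of $S$, this forces $\sum\lambda_iq_i=0$ on $D$.

Repeating the argument gives $\sum\lambda_i^mq_i=0$ for all $m$, so each $q_i$ vanishes on $D$. Each nontrivial $q_i$ arising in the lemma is a product of two nonzero real eigenfunctions. One of these would then vanish on an open subset of $D$, contradicting (F2). ∎

When the density changes in the direction $h$, a simple eigenvalue has derivative $-\sigma_j\int h\varphi_j^2$. Lemma 3.4 therefore says that $(\sigma_1,\dots,\sigma_N)$ is a submersion as a function of $\gamma$, even if $\gamma$ is varied only on $D$.

To use this uniformly, consider problems parametrised by a metric space $X$, possibly with resonators of size zero. A *system of controls* multiplies the density of the problem $p\in X$, on all its components, by $1+\sum_{i=1}^n\xi_ih_{i,p}$. Here $\xi\in\mathbb R^n$ is small and the $h_{i,p}$ are uniformly bounded. We use two kinds of controls: adding $\xi_ih_i$ to $\gamma$, and replacing $1/b$ by $(1+\xi_i)/b$ in a resonator.

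**Lemma 3.5.** *Suppose that all eigenvalues are continuous in $(p,\xi)$. Let each component of $E(p,\xi)\in\mathbb R^J$ be the sum of a fixed group of consecutive eigenvalues. Let $K\subset X$ be compact, and suppose that on $K\times\{0\}$ each group is separated from the rest of the spectrum. Then $D_\xi E$ is continuous near $K\times\{0\}$.*

*If moreover $D_\xi E$ is onto on $K\times\{0\}$, there is a continuous function $\xi(p,y)$, defined near $\{(p,E(p,0)):p\in K\}$, such that*
$$
E(p,\xi(p,y))=y,\qquad \xi(p,E(p,0))=0 .
$$

*Proof.* Let $\mathcal D_p$ be the self-adjoint operator of the problem $p$ in the $L^2$ space defined by its mass. With $h=\sum\xi_ih_{i,p}$, the perturbed equation is $\mathcal D_pu=\sigma(1+h)u$.

For $p$ near $K$, surround each group by a bounded contour at a uniformly positive distance from the spectrum. For $\zeta$ on the contour, $\mathcal D_p-\zeta(1+h)$ is invertible for all complex $\xi$ in a ball of fixed radius. By analytic perturbation theory [Kat, Ch. VII], $E(p,\cdot)$ is holomorphic and uniformly bounded on that ball. Its second derivatives are thus uniformly bounded near $0$. Together with the continuity of $E$, this gives the continuity of $D_\xi E$.

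Put $A_p=D_\xi E(p,0)$ and $B_p=A_p^T(A_pA_p^T)^{-1}$. The map $w\mapsto w+y-E(p,B_pw)$ is a contraction of a small ball, uniformly in the parameters. Take $\xi=B_pw$, where $w$ is its fixed point. ∎

By the first assertion, surjectivity is an open condition. It thus suffices to find controls at each point of $K$ separately, since finitely many of them then work on all of $K$.

## 4. Flexibility of the whole spectrum

Fix a flat family $\Omega_t$. We build $f_t$ in stages, making more and more eigenvalues independent of $t$. At each stage a density survives on a small disc, and it provides the corrections for the next stage.

### 4.1. Stages and configurations

A *stage* consists of radii $0<\rho<R\le R_0$ and continuous families $f_t\in C_c^\infty(D_{R_0})$ and $\gamma_t\in C(\overline{D_\rho})$ such that
$$
\|f_t\|_\omega<1,\qquad f_t=0\text{ on }D_R,\qquad\gamma_t>1 .
$$
It defines the pairs $(\Omega_t(f_t),\beta[\gamma_t])$. A problem is *tuned* to $\ell_1<\dots<\ell_N$ if $\sigma_k=\ell_k$ for $1\le k\le N$ and $\sigma_{N+1}>\ell_N$. A stage is tuned if all its pairs are. We always put $\ell_0=0$.

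Let $0<\varepsilon<1-\sup_t\|f_t\|_\omega$. A stage $(R',\rho',f'_t,\gamma_t')$ is an *$\varepsilon$-refinement tuned to $\ell_1,\dots,\ell_{N'}$* if it is tuned to these values and, for every $t$:

**(R1)** $R'\le R/2$, the function $f_t'-f_t$ is supported in $D_R$, and $\|f'_t-f_t\|_\omega<\varepsilon$.

**(R2)** The total mass increases by less than $\varepsilon$.

**(R3)** For each $k\le N'$ there is a $(k+1)$-dimensional space of smooth functions on $\mathbb R^d$, vanishing on $Q_{R'}$, on which the Rayleigh quotient of the new pair is less than $\ell_k+\varepsilon$.

Fix a stage, $\varepsilon$ and the height $L$. A *configuration* is a tuple $\big(t,\gamma,(z_i,r_i,b_i)_{i\le M}\big)$, where $t\in[0,1]$, $\gamma>1$, $r_i\ge0$, $b_i>0$, and the closed discs $\{|x'-z_i|\le r_i\}$ are disjoint and lie in the collar $D_R\setminus\overline{D_\rho}$. It represents $(\Omega_t(f_t),\beta[\gamma])$ with these resonators attached. We require that, compared with the stage at time $t$, the graph changes by less than $\varepsilon$ in $\|\cdot\|_\omega$ and the total mass increases by less than $\varepsilon$.

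Both of these quantities are continuous in the parameters, by (3.2) and because a resonator adds total mass $O(r^{d-2})$. Hence the space $P_M$ of configurations is a relatively open subset of a convex set in a Banach space. By Lemma 3.1, all eigenvalues are continuous on $P_M$. A path in $P_M$ is *monotone* if $t$ is non-decreasing along it and goes from $0$ to $1$.

**Proposition 4.1.** *Let $K\subset P_M$ be a compact set of configurations tuned to $\ell_1,\dots,\ell_{N'}$, with $b_i\mu_2/\mu_1>\ell_{N'}$ for all $i$. If every neighbourhood of $K$ contains a monotone path, then the stage has an $\varepsilon$-refinement tuned to $\ell_1,\dots,\ell_{N'}$.*

*Proof.* At a point of $K$, each of $\sigma_1,\dots,\sigma_{N'}$ is either a simple eigenvalue of the underlying pair or the frequency of a resonator of size zero. The former are controlled independently through $\gamma$, by Lemma 3.4, and the latter through the $b_i$. Lemma 3.5 gives a continuous map from a neighbourhood of $K$ to the tuned configurations, which changes only $\gamma$ and the $b_i$.

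Take a monotone path in this neighbourhood, parametrised by $s\in[0,1]$. For small $\theta>0$, add $\theta$ to every $r_i$ and replace $t(s)$ by $(1-\theta)t(s)+\theta s$. The path stays in the neighbourhood and can now be parametrised by $t$. Applying the map above gives a continuous family of tuned pairs $(\Omega_t(\tilde f_t),\tilde\beta_t)$, with $\tilde\beta_t\ge1$ and $\tilde\beta_t=\mathbf 1_S+\tilde\gamma_t$ on $D_\rho$.

By (F1), for each $t$ and $k\le N'$ there is a $(k+1)$-dimensional space of smooth functions vanishing near $0$ on which the Rayleigh quotient is less than $\ell_k+\varepsilon$. The same space works on a compact neighbourhood of $t$, so finitely many spaces suffice. Choose $\rho'<\rho/4$ so that all of them vanish on $Q_{2\rho'}$.

Apply Proposition 3.3 to $(\tilde f_t,\tilde\beta_t)$ with radii $\rho'<R$. Then apply Lemma 3.5 with
$$
X=[0,1]\times(\mathbb N\cup\{\infty\}),\qquad K=[0,1]\times\{\infty\},\qquad E=(\sigma_1,\dots,\sigma_{N'}),
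$$
and with controls in $C(\overline{D_{\rho'}})$. Surjectivity follows from Lemma 3.4. For large $n$, a small correction of $\tilde\gamma_t$ on $\overline{D_{\rho'}}$, continuous in $t$, makes the homogenised pairs tuned. Their graphs vanish on $D_{R'}$ for some $R'\in(\rho',2\rho')$, so they form a stage. The strict inequalities in (R1)–(R3) persist for large $n$ by parts 1 and 2 of Proposition 3.3. ∎

### 4.2. Freezing eigenvalues

**Proposition 4.2.** *Let a stage be tuned to $\ell_1,\dots,\ell_N$, where $N\ge1$. Let $\Lambda>\ell_N$, and let $\varepsilon$ be as above. For $M\in\mathbb N$ put*
$$
\delta=\frac{\Lambda-\ell_N}{M},\qquad \ell_k=\ell_N+(k-N)\delta\quad(k>N).
$$
*For all sufficiently large $M$, the stage has an $\varepsilon$-refinement tuned to $\ell_1,\dots,\ell_{N+M}$.*

*Proof.* Choose $J>N$ and a thin open tube $\mathcal T=\{(t,\gamma):\|\gamma-\gamma_t\|_\infty<\tau\}\subset P_0$ in which $\sigma_1,\dots,\sigma_N$ are simple and $\sigma_J>\Lambda$. Using (3.1), fix $L$ so that
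$$
\ell_N\,\mu_2/\mu_1>\sup_{\mathcal T}\sigma_{J+1}.
$$
All frequencies below will exceed $\ell_N$, so overtones play no role.

**Step 1. A path with simple eigenvalues.** We use the classical fact that multiple eigenvalues have codimension two; compare [Tey]. By Lemma 3.4,
$$
\{\gamma:(t,\gamma)\in\mathcal T,\ \sigma_k=\ell_k\text{ for }k\le N\}
$$
is a Banach manifold. Let $\mathcal M_t$ be its component containing $\gamma_t$. For $m\ge2$, let $Z_m\subset\mathcal M_t$ be the closed set where one of $\sigma_1,\dots,\sigma_J$ has multiplicity at least $m$. It is empty for large $m$, since the densities in the tube are uniformly comparable.

Near a density at which an eigenvalue $\lambda$ has multiplicity exactly $m$, the nearby eigenvalues are those of a smooth symmetric $m\times m$ matrix $H(\gamma)$. Its differential is $h\mapsto\big(-\lambda\int h\psi_a\psi_b\big)_{a,b}$, where $(\psi_a)$ is an orthonormal basis of the eigenspace. If the multiplicity persists, then $H_{11}-H_{22}=H_{12}=0$. By Lemma 3.4, these equations define a submanifold of codimension two in $\mathcal M_t$.

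Thus $Z_m\setminus Z_{m+1}$ is locally contained in finitely many submanifolds of codimension two. Removing these sets in decreasing order of $m$ shows that $\mathcal M_t\setminus Z_2$ is open, dense and path connected.

Lemma 3.5 gives a continuous map $\Pi(t,h)$, defined for $h$ in a small ball of $C(\overline{D_\rho})$, which corrects $\gamma_t+h$ to a tuned density and leaves it alone if it is already tuned. Since the ball is connected, $\Pi(t,h)\in\mathcal M_t$. For each $t_0$, choose a small $h$ with $\gamma_{t_0}+h\in\mathcal M_{t_0}\setminus Z_2$. Then $\Pi(t,h)\in \mathcal M_t\setminus Z_2$ for $t$ near $t_0$.

Cover $[0,1]$ by finitely many such intervals, and join consecutive pieces inside $\mathcal M_t\setminus Z_2$ at fixed $t$. We obtain a monotone path $s\mapsto(t(s),\gamma(s))$ in $\mathcal T$, tuned to $\ell_1,\dots,\ell_N$, along which $\sigma_1(s),\dots,\sigma_J(s)$ are simple.

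For $\eta>0$ let
$$
Y_\eta=\{(s,y):\ y=(y_j)_{N<j\le J},\ |y_j-\sigma_j(s)|\le\eta\}.
$$
By Lemmas 3.4 and 3.5, for small $\eta$ there is a continuous family $(t(s),\gamma(s,y))\in\mathcal T$, $(s,y)\in Y_{2\eta}$, whose first $J$ nonzero eigenvalues are
$$
\ell_1,\dots,\ell_N,\,y_{N+1},\dots,y_J.
$$
We take $\eta$ so small that consecutive terms of $\sigma_N,\dots,\sigma_{J+1}$ differ by more than $4\eta$ throughout this family.

**Step 2. Exchanging an eigenvalue with a resonator.** Fix concentric closed discs $C\Subset C'$ in the collar, and fix $N<j\le J$. Let $\varphi_j$ be the $j$-th eigenfunction associated with $(s,y)\in Y_\eta$. By Lemma 3.1 and elliptic regularity, $|\varphi_j|$ varies continuously on $C$. By (F2) and compactness, $\max_C|\varphi_j|\ge\kappa$ for some $\kappa>0$. Let $\mathcal A$ be the compact set of triples $(s,y,z)\in Y_\eta\times C$ with $|\varphi_j(z)|\ge\kappa$.

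For such a triple, $|w|\le\eta$ and small $r\ge0$, consider the configuration
$$
\big(t(s),\ \gamma(s,y+we_j),\ (z,r,y_j-w)\big)\in P_1 .
$$
When $r=0$, its eigenvalues $\sigma_j,\sigma_{j+1}$ equal $y_j\mp|w|$. Hence at $r=0$ the vector
$$
E=(\sigma_1,\dots,\sigma_{j-1},\ \sigma_j+\sigma_{j+1},\ \sigma_{j+2},\dots,\sigma_{J+1})
$$
does not depend on $w$, and by Lemma 3.4 it is a submersion in $\gamma$. By Lemma 3.5, for $r\le r_0$ we can correct $\gamma$ continuously so that $E$ keeps this value, with no correction at $r=0$. Here $r_0>0$ is uniform over $\mathcal A$, and so small that the resonator stays over $C'$.

Let $g(w,r)=\sigma_{j+1}-\sigma_j$ for the corrected configuration, so that $g(w,0)=2|w|$. After decreasing $r_0$, we have $g>0$ whenever $r>0$, for all triples in $\mathcal A$. Indeed, along a sequence of zeros with $r\to0$ we would have $w\to0$, and a convergent subsequence would contradict Lemma 3.2.

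By compactness there is $\delta_0>0$, independent of the triple and of $j$, such that $g\ge\delta_0$ on the top and lateral sides of the rectangle $[-\eta,\eta]\times[0,r_0]$. For $0<\delta<\delta_0$, the level set $\{g=\delta\}$ separates $(0,0)$ from $(0,r_0)$, and it meets the boundary only at $(\pm\delta/2,0)$.

If a closed subset of a rectangle separates two points, then so does one of its components [Kur, §57]. Such a component meets both boundary arcs from $(0,0)$ to $(0,r_0)$, so it contains both points $(\pm\delta/2,0)$. Its image is a compact connected set of configurations on which $t$ and $\sigma_1,\dots,\sigma_{J+1}$ are constant, and which contains
$$
\big(t(s),\ \gamma(s,y\pm\tfrac\delta2e_j),\ (z,0,y_j\mp\tfrac\delta2)\big).
$$
We call this set an *exchange*.

**Step 3. Moving along the grid.** Take $M$ so large that $\delta<\min(\delta_0,\eta)$, and put $N'=N+M$. Divide the range of $s$ into finitely many closed intervals. If they are short enough, on each we can choose a constant vector $y$, with entries among the $\ell_k$, such that $|y_j-\sigma_j(s)|\le\delta$ for $N<j\le J$.

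Park $M$ resonators of size zero at distinct points of the collar outside $C'$. Assign their frequencies as follows:

- one resonator has frequency $\ell_k$ for each $N<k\le N'$ such that $\ell_k$ is not an entry of $y$;
- the remaining ones have frequency $\ell_{N'+1}$.

With these resonators attached, $(t(s),\gamma(s,y))$ is tuned to $\ell_1,\dots,\ell_{N'}$ as $s$ runs through the interval.

At the common endpoint of two intervals, keep $s$ fixed and pass from one vector to the next, moving one entry at a time by $\delta$. All intermediate vectors lie in $Y_\eta$, so their entries stay distinct and above $\ell_N$. Suppose that an entry moves between $\ell_k$ and $\ell_{k+1}$.

If $k>N'$, move it linearly. The configuration remains tuned.

If $k\le N'$, some resonator has the destination value as its frequency. This is also true when the destination is $\ell_{N'+1}$, because the number of resonators with that frequency equals the number of entries of $y$ not exceeding $\ell_{N'}$. Move this resonator, at size zero, to a point $z$ allowed in Step 2 for the midpoint of the two vectors. The other resonators can be avoided since $d-1\ge2$. Perform the exchange, and move the resonator back. All configurations involved are tuned, and the assignment rule holds again afterwards.

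Let $K\subset P_M$ be the union of these finitely many paths and exchanges. Each exchange is a connected subset of a slice $\{t=\text{const}\}$, and the slices are locally path connected. Hence every neighbourhood of $K$ contains a monotone path, and Proposition 4.1 applies. ∎

### 4.3. Passing to the limit

*Proof of Theorem 1.5.* **Starting a family.** Suppose that $0<\ell_1<\dots<\ell_N$ are given. Take the stage with $R=\min(R_0,\varepsilon_i)/2$, $f_t=0$ and $\gamma_t=2$. Choose $\rho$ so small that the total mass exceeds the area by less than $\varepsilon_i/4$.

Choose $c_i>0$ with $c_i\ell_N<\min_t\sigma_1$, and choose $L$ with $\mu_2/\mu_1>\ell_N/\ell_1$. Attaching resonators of size zero with frequencies $c_i\ell_1,\dots,c_i\ell_N$ gives a monotone path of tuned configurations. Proposition 4.1 then gives a refinement tuned to $c_i\ell_1,\dots,c_i\ell_N$.

**The induction.** Begin with $N=1$ and any $\ell_1>0$. In round $i$, start the $i$-th family with the current list. Then apply Proposition 4.2 to each family $i'\le i$, with $\Lambda=c_{i'}(\ell_N+1)$ and a common large $M$. This extends the list up to the value $\ell_N+1$, so $\ell_k\to\infty$. If there are finitely many families, take $\ell_1$ small and start them all at once with $c_i=1$. For the $n$-th refinement of the $i$-th family, use the tolerance $\varepsilon^{(n)}=2^{-n-1}\varepsilon_i$, $n\ge1$.

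**The limit domains.** Fix $i$, drop it from the notation, and write $\ell_k$ for $c_i\ell_k$. Let $R_n$ and $f^n_t$ belong to the $n$-th refinement. By (R1), $f^n_t$ converges in $\|\cdot\|_\omega$, uniformly in $t$, to a function $f_t$. Outside $D_{R_n}$ we have $f_t=f_t^n$. Inside it,
$$
|f_t(x')|\le|x'|\sum_{m>n}\varepsilon^{(m)}.
$$
This proves assertion 1. It also shows that $\Omega'=\Omega_t(f_t)$ coincides with $\Omega_t(f^n_t)$ outside $Q_{R_n}$, where the density of the $n$-th stage equals $1$.

The area of $\partial\Omega'\setminus Q_{R_n}$ is thus at most the total mass of that stage. By (R2), this gives the upper bound in assertion 2. The lower bound holds because a graph has at least the area of its base.

**The spectrum.** Let $H_0\subset H^1(\Omega')$ consist of the functions vanishing near $0$. It is dense by (F1). For large $n$, a given finite-dimensional subspace of $H_0$ is also a test space for the $n$-th stage, with the same energy and mass. Therefore
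$$
\sup_{u\in F\setminus\{0\}}\frac{\int_{\Omega'}|\nabla u|^2}{\int_{\partial\Omega'}u^2}\ge\ell_k\qquad\text{whenever }F\subset H_0,\ \dim F=k+1. \tag{4.1}
$$
Conversely, for large $n$, (R3) gives a $(k+1)$-dimensional space $F_{k,n}\subset H_0$, vanishing on $Q_{R_n}$, on which the quotient is less than $\ell_k+\varepsilon^{(n)}$.

It remains to control the trace, which is defined locally on $\partial\Omega'\setminus\{0\}$. Given $k$, take $n$ large with $\ell_k+\varepsilon^{(n)}<\ell_{k+1}$. Every $u\in H_0$ supported in $Q_{R_n}$ satisfies
$$
\ell_{k+1}\int_{\partial\Omega'}u^2\le\int_{\Omega'}|\nabla u|^2,\tag{4.2}
$$
since otherwise $F_{k,n}\oplus\mathbb Ru$ would contradict (4.1). By the approximation in (F1) and Fatou's lemma, (4.2) holds for all $u\in H^1(\Omega')$ supported in $Q_{R_n}$.

Take $\zeta\in C_c^\infty(Q_{R_n})$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. For every $u\in H^1(\Omega')$,
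$$
\int_{\partial\Omega'}\zeta^2u^2\le\frac2{\ell_{k+1}}\int_{\Omega'}\big(|\nabla u|^2+|\nabla\zeta|^2u^2\big).
$$
Away from $0$ the boundary is $C^1$, so the trace and the embedding in $L^2$ are locally compact there. It follows that the trace is bounded. It also follows that a weakly null sequence $(u_m)$ in the unit ball of $H^1(\Omega')$ satisfies
$$
\limsup_{m\to\infty}\int_{\partial\Omega'}u_m^2\le \frac{2}{\ell_{k+1}}.
$$
Since $k$ is arbitrary, the trace is compact.

The boundary is continuous, so $H^1(\Omega')\to L^2(\Omega')$ is compact as well [EE, Theorem V.4.17]. The Steklov spectrum is therefore discrete, and it is given by (2.1) with test spaces in $H_0$. Now (4.1) and the spaces $F_{k,n}$ give $\sigma_k(\Omega')=\ell_k$ for every $k$. ∎
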